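\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimB}{\dim_{\mathrm{box}}}

\begin{document}

\title[Dimension of Bounded Diagonal Orbits]{The Exact Dimension of the Set of Bounded\\ Diagonal Orbits in Positive Characteristic}
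\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal group acts on the space of unimodular lattices in $\F_q((1/t))^n$, and its bounded orbits correspond to products of $n$ linear forms that stay away from zero. For every finite field and every odd prime $n$, the set of lattices with bounded orbit is shown to have Hausdorff dimension exactly $2(n-1)$. This is twice the value found by Einsiedler, Katok and Lindenstrauss over the real numbers. The dimension of every compact invariant set is also computed. Its Hausdorff and box dimensions agree, and the values that occur are precisely $n-1$ and the numbers $(n-1)(1+1/j)$, $j\geq1$. For three linear forms, an explicit family of maximal dimension is given as a case study.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which products of $n$ independent linear forms in $n$ variables stay away from zero on the nonzero integer points? Norm forms of totally real fields do, and for $n=2$ badly approximable numbers give many other examples. In 1955, Cassels and Swinnerton-Dyer \cite{CSD} asked whether multiples of integral forms are the only examples for $n=3$. They showed that a positive answer implies Littlewood's conjecture. Margulis \cite{MargulisProblems} stated the dynamical version: for $n\geq 3$, every bounded orbit of the diagonal group in $\SL_n(\mathbb R)/\SL_n(\Z)$ should be compact.

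Einsiedler, Katok and Lindenstrauss \cite{EKL} classified the invariant measures of positive entropy and deduced that this prediction is correct at the level of dimension. The set of real lattices with bounded orbit has Hausdorff dimension $n-1$, the dimension of a single orbit. For diagonal groups of smaller rank, irregular bounded orbits are constructed in \cite{Inhom}.

The study of such questions for Laurent series goes back to Davenport and Lewis \cite{DL}. Over finite fields the answers can be unexpected. The $t$-adic Littlewood conjecture of de Mathan and Teuli\'e \cite{dMT} was disproved in characteristic $3$ by Adiceam, Nesharim and Lunnon \cite{ANL}, and in every odd characteristic by Lai and Sprang \cite{LS}. Lower bounds for the size of its exceptional set are given in \cite{BPZ}, and \cite{Hofer} reviews what remains open.

The closest earlier work is the measure classification of Einsiedler, Lindenstrauss and Mohammadi \cite{ELM}. The field $\F_q((1/t))$ has infinitely many closed subfields of finite index, and their theorem shows that measures of positive entropy come from groups defined over these subfields. The real dimension argument relies on the fact that no measure of positive entropy has compact support, so it does not carry over. To our knowledge, the dimension of the set of bounded orbits in positive characteristic has not been determined for any $n\geq3$.

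In this paper we determine it for every finite field and every odd prime $n$, which includes the case $n=3$ of \cite{CSD}. The answer is $2(n-1)$. We obtain it from a formula valid for each nonempty compact invariant set $Y$,
\[
\dimH Y=\dimB Y=(n-1)\Big(1+\frac{n}{d(Y)}\Big),
\]
where $d(Y)$ is the least index of a closed subfield whose special linear group has a compact orbit in $Y$ (Theorem \ref{thm:formula}). We then prove that the possible finite indices are exactly the multiples of $n$, which gives the complete list of dimensions (Theorem \ref{thm:main}).

The passage from dimension to entropy follows the strategy of \cite{EKL}, and the main external input is the theorem of \cite{ELM}. An exact value requires this passage to be made without loss. We use $n$ singular diagonal elements, each of which resolves one row and one column of a matrix, and combine them through a Loomis--Whitney inequality on a congruence subgroup. The compact orbits come from the classical cocompact lattices attached to division algebras. In rank one, anisotropic subgroups were used in a similar way by Hines \cite{Hines} to produce badly approximable complex numbers.

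\subsection{Lattices over Laurent Series}

Let $q$ be a power of a prime $p$, and put
\[
R\coloneqq\F_q[t],\quad K\coloneqq\F_q(t),\quad k\coloneqq\F_q((1/t)),\quad \pi\coloneqq 1/t,\quad \oo\coloneqq\F_q[[\pi]].
\]
The absolute value of $k$ is normalized by $|t|=q$. Vectors and matrices carry the maximum norm, and $E_{ij}$ are the matrix units. For $n\geq2$, let
\[
G\coloneqq\SL_n(k),\qquad X\coloneqq G/\SL_n(R),
\]
and let $A\subset G$ be the diagonal subgroup. We regard points of $X$ as lattices $gR^n\subset k^n$. By Mahler's criterion, a subset of $X$ is relatively compact if and only if the nonzero vectors of its lattices are uniformly bounded away from zero.

\begin{Definition}
We denote by $\cB$ the set of $x\in X$ for which $Ax$ is relatively compact.
\end{Definition}

The product $v_1\cdots v_n$ is $A$-invariant. A vector can be made short by $A$ exactly when this product is small. Hence
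\begin{equation}\label{eq:union}
\cB=\bigcup_{m\geq0}Y_m,\qquad Y_m\coloneqq\{x\in X: |v_1\cdots v_n|\geq q^{-m}\text{ for all }v\in x\setminus\{0\}\},
\end{equation}
and each $Y_m$ is compact and $A$-invariant.

\subsection{Congruence Subgroups and Gauss Coordinates}

For $r\geq1$, let $G_r$ be the group of $g\in\SL_n(\oo)$ with $g\equiv I \bmod \pi^r$, and let $A_r\coloneqq A\cap G_r$. We give $G_1$ the distance $\|g-g'\|$. We give $X$ the ultrametric of diameter $1$ whose closed balls of radius $q^{-r}$ are the $G_r$-orbits, and we call $\cP_r$ the partition into these orbits. The maps $g\mapsto gx$ are local isometries from $G_1$ to $X$, and each element of $G$ acts on $X$ by a locally bi-Lipschitz map.

\begin{Lemma}\label{lem:gauss}
Fix an ordering of the indices. Each $g\in G_1$ factors uniquely as $g=bu^-u^+$, with $b\in A_1$ and with $u^-,u^+\in G_1$ lower and upper unitriangular. The first $n-1$ diagonal entries of $b-I$ and the free entries of $u^\pm$ define an isometry from $G_1$ onto $(\pi\oo)^{n^2-1}$.
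\end{Lemma}

\begin{proof}
The leading principal minors of $g$ are congruent to $1$ modulo $\pi$, so the Gauss factorization exists and is unique. The coordinate map and its inverse are given by quotients of integer polynomials whose denominators take unit values. Both are therefore $1$-Lipschitz.
\end{proof}

\begin{Definition}
For $i\in\{1,\dots,n\}$, let $a_i\in A$ have $i$-th diagonal entry $t^{n-1}$ and all other diagonal entries $t^{-1}$. For $\ell\geq0$, let
\[
D_i(r,\ell)\coloneqq\{g\in G_r: g_{ij},g_{ji}\in\pi^{r+\ell}\oo\ \text{ for all } j\neq i\}.
\]
\end{Definition}

The set $D_i(r,\ell)$ is a group, because it is defined by being block diagonal modulo $\pi^{r+\ell}$. For $j\neq i$, conjugation by $a_i$ multiplies $g_{ij}$ by $t^n$ and $g_{ji}$ by $t^{-n}$. It fixes all other entries. Thus
\begin{equation}\label{eq:bowen}
D_i(r,nT)=\bigcap_{|s|\leq T}a_i^{-s}G_ra_i^{s}.
\end{equation}
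If the index $i$ is placed first in Lemma \ref{lem:gauss}, then $g_{ij}=b_{ii}u^+_{ij}$ and $g_{ji}=b_{jj}u^-_{ji}$. So $D_i(r,\ell)$ is a coordinate box. An isometry preserves the number of small balls in a set, and therefore
\begin{equation}\label{eq:index}
[D_i(r,\ell):D_i(r',\ell)]=q^{(n^2-1)(r'-r)},\qquad r'\geq r,
\end{equation}
for every $\ell$.

\subsection{Subfield Orbits}

An infinite closed subfield $k'\subset k$ contains an element $y$ with $|y|>1$. It then contains $\F_p((1/y))$, so its index $d=[k:k']$ is finite. Multiplication by $z\in k'$ scales the Haar measure of $k'$ by $|z|^{1/d}$. Consequently, for fixed $\lambda\in k^\times$ and $r\geq1$,
\begin{equation}\label{eq:regular}
[\lambda k'\cap\pi^r\oo:\lambda k'\cap\pi^{r+\ell}\oo]\asymp q^{\ell/d},\qquad \ell\geq0.
\end{equation}

\begin{Definition}
A subfield group of index $d$ is a group
\[
L=\lambda\SL_n(k')\lambda^{-1},
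\]
where $k'\subset k$ is a closed subfield of index $d$ and $\lambda=\diag(\lambda_1,\dots,\lambda_n)\in\GL_n(k)$. A subfield orbit of index $d$ is a compact orbit $Lx\subset X$ of such a group. For $Y\subset X$, we let $d(Y)$ be the least index of a subfield orbit contained in $Y$, with $d(Y)=\infty$ if there is none.
\end{Definition}

Since $k^\times/k'^\times$ is compact, $A\cap L$ is cocompact in $A$. Hence $ALx$ is a compact $A$-invariant set for every subfield orbit $Lx$. The following converse will be needed.

\begin{Lemma}\label{lem:standard}
Let $k'\subset k$ be an infinite closed subfield and $L=h\SL_n(k')h^{-1}$, with $h\in\GL_n(k)$. If $A\cap L$ is cocompact in $A$, then $L$ is a subfield group.
\end{Lemma}

\begin{proof}
Put $\fB=hM_n(k')h^{-1}$. By cocompactness, there is $a\in A\cap L$ whose diagonal entries have pairwise distinct absolute values. These entries are simple roots of a polynomial over $k'$. Conjugates over the complete field $k'$ have equal absolute values, so the entries lie in $k'$. By Lagrange interpolation, each $E_{ii}$ is a polynomial in $a$ over $k'$ and belongs to $\fB$.

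It follows that $\fB=\bigoplus_{i,j}(\fB\cap kE_{ij})$. Each summand is nonzero, since $\fB$ spans $M_n(k)$ over $k$, and so each summand is a line over $k'$. Choose $\lambda_i\neq0$ with $\lambda_iE_{i1}\in\fB$. Multiplying on the right by $\lambda_jE_{j1}$ shows that $\fB\cap kE_{ij}=\lambda_i\lambda_j^{-1}k'E_{ij}$. Hence $\fB=\lambda M_n(k')\lambda^{-1}$.
\end{proof}

\subsection{Entropy and Measure Rigidity}

Let $a$ be a homeomorphism of a compact metric space and $\cP$ a finite partition into clopen sets. We use the variational principle and the following standard facts, see \cite{Walters}. The function $\mu\mapsto h_\mu(a,\cP)$ on invariant probability measures is affine and upper semicontinuous. In particular, it commutes with integral averages of invariant measures.

We also use the following case of \cite[Theorem 1.1]{ELM}, which applies because $\SL_n(R)$ is a lattice of inner type.

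\begin{Theorem}[Einsiedler--Lindenstrauss--Mohammadi]\label{thm:ELM}
Let $n$ be an odd prime. Let $\mu$ be an $A$-invariant ergodic probability measure on $X$ with $h_\mu(a)>0$ for some $a\in A$. Then there are an infinite closed subfield $k'\subset k$, a conjugate $L$ of $\SL_n(k')$ with $A/(A\cap L)$ compact, and a closed orbit $Lx$ carrying an $L$-invariant probability measure $\nu$, such that
\[
\mu=\int_{A/(A\cap L)}b_*\nu\,\mathrm db.
\]
\end{Theorem}

\section{The Dimension of Compact Invariant Sets}

We begin with the sets $ALx$, whose dimension and entropy can be estimated directly. We then bound the number of $D_i(r,\ell)$-orbits that meet an arbitrary compact invariant set, and combine the $n$ bounds. The section ends with an explicit example.

\subsection{Dimension and Entropy of Subfield Orbits}

\begin{Proposition}\label{prop:orbit}
Let $n\geq2$, let $Lx$ be a subfield orbit of index $d$, and put $Z=ALx$. Then
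\begin{equation}\label{eq:dimZ}
\dimH Z=(n-1)\Big(1+\frac nd\Big).
\end{equation}
Moreover, every $a_i$-invariant probability measure $\mu$ on $Z$ satisfies
\begin{equation}\label{eq:entZ}
h_\mu(a_i)\leq\frac{n(n-1)}{d}\log q.
\end{equation}
\end{Proposition}

\begin{proof}
The set $Z$ is a countable union of sets $bA_1(L\cap G_1)y$, with $b\in A$ and $y\in Lx$. It therefore has the same dimension as $A_1(L\cap G_1)$. By uniqueness, the Gauss factors of an element of $L\cap G_1$ lie in $L$. In the coordinates of Lemma \ref{lem:gauss}, the set $A_1(L\cap G_1)$ is thus
\[
(\pi\oo)^{n-1}\times\prod_{i\neq j}\big(\lambda_i\lambda_j^{-1}k'\cap\pi\oo\big).
\]
This is a compact additive group. By \eqref{eq:regular}, its balls of radius $\varepsilon$ have Haar measure comparable to $\varepsilon^{\,n-1+n(n-1)/d}$. This proves \eqref{eq:dimZ}.

For the entropy, fix $r\geq1$ and put
\[
U_T\coloneqq\bigcap_{s=0}^Ta_i^{-s}G_ra_i^s=\{g\in G_r: g_{ij}\in\pi^{r+nT}\oo\ \text{ for all }j\neq i\}.
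\]
Each $U_T$-orbit lies in one atom of $\bigvee_{s=0}^Ta_i^{-s}\cP_r$, so it suffices to count the orbits that meet $Z$. Since $A/(A\cap L)$ and $Lx$ are compact, $Z$ is covered by finitely many sets $A_r(L'\cap G_r)y$. Here each $L'$ is an $A$-conjugate of $L$, and hence a subfield group of index $d$.

For $g\in G_r$, the coset $U_Tg$ is determined by the $n-1$ ratios $g_{ij}/g_{ii}$ modulo $\pi^{r+nT}$. For $g\in L'\cap G_r$, each ratio lies in a fixed set of the form $\lambda' k'\cap\pi^r\oo$. By \eqref{eq:regular}, the group $L'\cap G_r$ meets $O(q^{n(n-1)T/d})$ cosets. As $A_r\subset U_T$, the set $Z$ meets $O(q^{n(n-1)T/d})$ orbits of $U_T$. This bounds $h_\mu(a_i,\cP_r)$ by the right side of \eqref{eq:entZ}. Now let $r\to\infty$.
\end{proof}

\subsection{Counting Along One Row and One Column}

Let $Y\subset X$ be nonempty, compact and $A$-invariant. Fix $r>n$ so large that $g\mapsto gy$ is injective on $G_{r-n}$ for every $y\in Y$. From now on, partitions are restricted to $Y$.

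\begin{Definition}
Let $N_i(\ell)$ be the number of $D_i(r,\ell)$-orbits that meet $Y$, and let $N(\ell)$ be the number of $G_{r+\ell}$-orbits that meet $Y$.
\end{Definition}

\begin{Lemma}\label{lem:atoms}
For $r'\geq r$, the atoms of $\bigvee_{|s|\leq T}a_i^{-s}\cP_{r'}$ are the nonempty intersections of $Y$ with the $D_i(r',nT)$-orbits. Moreover, $h_\mu(a_i)=h_\mu(a_i,\cP_r)$ for every $a_i$-invariant probability measure $\mu$ on $Y$.
\end{Lemma}

\begin{proof}
By \eqref{eq:bowen}, two points of $Y$ in one orbit lie in one atom. Conversely, let $x,y\in Y$ satisfy $a_i^sy=g_sa_i^sx$, with $g_s\in G_{r'}$, for $|s|\leq T$. The elements $g_{s+1}$ and $a_ig_sa_i^{-1}$ both lie in $G_{r-n}$, and both send $a_i^{s+1}x$ to $a_i^{s+1}y$. They are therefore equal. Hence $g_s=a_i^sg_0a_i^{-s}$, and $g_0\in D_i(r',nT)$.

By \eqref{eq:index}, each atom for $r$ splits into a number of atoms for $r'$ that is bounded independently of $T$. So $h_\mu(a_i,\cP_{r'})=h_\mu(a_i,\cP_r)$. The diameters of the atoms of $\cP_{r'}$ tend to zero, and the second claim follows.
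\end{proof}

\begin{Proposition}\label{prop:rowcolumn}
Let $n$ be an odd prime. For every $i$,
\[
\limsup_{\ell\to\infty}\frac{\log_qN_i(\ell)}{\ell}\leq\frac{2(n-1)}{d(Y)}.
\]
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:atoms} and subadditivity, the limit
\[
\eta\coloneqq\lim_{T\to\infty}\frac{\log N_i(nT)}{2T+1}
\]
exists and is at most the topological entropy of $a_i$ on $Y$. Since $N_i$ is nondecreasing, it is enough to prove
\begin{equation}\label{eq:eta}
\eta\leq\frac{n(n-1)}{d(Y)}\log q.
\end{equation}
We may assume that $\eta>0$. Let $0<\eta'<\eta$. The variational principle gives an $a_i$-invariant probability measure $\mu$ on $Y$ with $h_\mu(a_i)>\eta'$.

Each $b\in A$ commutes with $a_i$, so $b_*\mu$ is $a_i$-invariant and has the same entropy as $\mu$. Average these measures over a F\o lner sequence of $A$ and take a weak limit. By Lemma \ref{lem:atoms}, entropy is computed by the single clopen partition $\cP_r$. It is therefore preserved by the averaging and cannot drop in the limit. We obtain an $A$-invariant measure on $Y$ whose entropy exceeds $\eta'$, and so one of its $A$-ergodic components $\mu'$ satisfies $h_{\mu'}(a_i)>\eta'$.

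By Theorem \ref{thm:ELM} and Lemma \ref{lem:standard}, the support of $\mu'$ is $ALx$, where $L$ is a subfield group and $Lx$ is closed. This support lies in $Y$. Hence $Lx$ is a subfield orbit, of index at least $d(Y)$. Now \eqref{eq:entZ} bounds $\eta'$ by the right side of \eqref{eq:eta}. Let $\eta'\to\eta$.
\end{proof}

\subsection{A Loomis--Whitney Inequality}

The quotient maps $G_r\to D_i(r,\ell)\backslash G_r$ are not linear, but they become coordinate projections between two consecutive scales. We therefore argue one scale at a time, as is usual for nonlinear inequalities of Loomis--Whitney type, compare \cite{BB}. At each scale we apply Shearer's inequality \cite{CGFS}: if every coordinate of a finite random vector $\xi$ belongs to exactly two of the sets $S_1,\dots,S_n$, then $2H(\xi)\leq\sum_iH(\xi|_{S_i})$. Here $H$ is Shannon entropy.

\begin{Proposition}\label{prop:LW}
Suppose that a nonempty set $E\subset G_r$ meets $M$ cosets $G_{r+\ell}\,g$ and $M_i$ cosets $D_i(r,\ell)\,g$. Then
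\[
M\leq q^{(n-1)\ell}\,(M_1\cdots M_n)^{1/2}.
\]
\end{Proposition}

\begin{proof}
Choose one point of $E$ in each of the $M$ cosets, and let $g$ be uniformly distributed on these points. For $0\leq m\leq\ell$, consider the random cosets
\[
C_m\coloneqq G_{r+m}\,g,\qquad C_m^i\coloneqq D_i(r,m)\,g.
\]
The variables $C_0$ and $C^i_0$ are constant. Also, $C_m$ is a function of $C_{m+1}$, while $C_m^i$ is a function of $C_{m+1}^i$ and a function of $C_m$.

Condition on $C_m=G_{r+m}\,g_0$, and write
\[
gg_0^{-1}\equiv I+\pi^{r+m}\xi \pmod{\pi^{r+m+1}},\qquad \xi\in M_n(\F_q),\quad \tr\xi=0.
\]
Knowing $C_{m+1}$ is then the same as knowing $\xi$. Let $S_i$ be the set of off-diagonal positions in row $i$ or column $i$. Two points with matrices $\xi$ and $\xi'$ lie in the same coset of $D_i(r,m+1)$ exactly when $\xi-\xi'$ vanishes on $S_i$. So knowing $C^i_{m+1}$ is the same as knowing $\xi|_{S_i}$.

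The diagonal of $\xi$ takes at most $q^{n-1}$ values, and each off-diagonal position belongs to exactly two of the sets $S_i$. Shearer's inequality gives
\begin{align*}
H(C_{m+1}\mid C_m)&\leq(n-1)\log q+\frac12\sum_{i=1}^nH(C^i_{m+1}\mid C_m)\\
&\leq(n-1)\log q+\frac12\sum_{i=1}^nH(C^i_{m+1}\mid C^i_m).
\end{align*}
Sum over $0\leq m<\ell$, and use $H(C_\ell)=\log M$ and $H(C^i_\ell)\leq\log M_i$.
\end{proof}

\subsection{The Dimension Formula}

\begin{Theorem}\label{thm:formula}
Let $n$ be an odd prime, and let $Y\subset X$ be nonempty, compact and $A$-invariant. Then the box dimension of $Y$ exists, and
\[
\dimH Y=\dimB Y=(n-1)\Big(1+\frac n{d(Y)}\Big),
\]
with the convention $n/\infty=0$.
\end{Theorem}

\begin{proof}
Cover $Y$ by $N(0)$ sets $G_ry$ with $y\in Y$. Identify each of them with $G_r$ and apply Proposition \ref{prop:LW}. This gives
\[
N(\ell)\leq N(0)\,q^{(n-1)\ell}\big(N_1(\ell)\cdots N_n(\ell)\big)^{1/2}.
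\]
By Proposition \ref{prop:rowcolumn}, the upper box dimension of $Y$ is at most
\[
n-1+\frac n2\cdot\frac{2(n-1)}{d(Y)}=(n-1)\Big(1+\frac n{d(Y)}\Big).
\]

If $d(Y)$ is finite, then $Y$ contains $ALx$ for a subfield orbit $Lx$ of index $d(Y)$. In that case \eqref{eq:dimZ} gives the same number as a lower bound for $\dimH Y$. If $d(Y)=\infty$, we use that $Y$ contains an $A$-orbit, which has dimension $n-1$. Finally, the Hausdorff dimension never exceeds the lower box dimension.
\end{proof}

\subsection{Case Study: Products of Three Linear Forms}

Before treating existence in general, we give an example that can be checked directly. Let $n=3$ and $q\equiv1\pmod3$. Choose a primitive cube root of unity $\omega\in\F_q$ and a non-cube $c\in\F_q$. Put
\[
u\coloneqq t^3,\qquad k'\coloneqq\F_q((1/u)),\qquad \rho\coloneqq u\,(1-c/u)^{1/3}\in k',
\]
and consider the independent linear forms
\[
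f_j(v)\coloneqq t^j\big(v_0+\omega^j\rho\,v_1+\omega^{2j}\rho^2v_2\big),\qquad j\in\{0,1,2\}.
\]

\begin{Proposition}\label{prop:example}
For every $h\in\GL_3(k')$ and every nonzero $v\in R^3$,
\[
\prod_{i=0}^2\Big|\sum_{j=0}^2h_{ij}f_j(v)\Big|\geq q^3|\det h|.
\]
\end{Proposition}

\begin{proof}
Let $\sigma_0$ be the automorphism of $k$ over $k'$ with $\sigma_0(t)=\omega^{-1}t$. The $k'$-linear operator $\sigma=\rho\,\sigma_0$ on $k$ satisfies $\sigma^3=u^2(u-c)$. Thus $K+\sigma K+\sigma^2K$ is a cyclic algebra of degree $3$ over $\F_q(u)$, and its reduced norm is the determinant over $k'$.

The place $u=c$ is inert in $K$, so every norm from $K$ has valuation divisible by $3$ there. Hence $u^2(u-c)$ is not a norm, and the cyclic algebra is a division algebra. The element $\delta=v_0+\sigma v_1+\sigma^2v_2$ is nonzero and lies in the order $R[\sigma]$. So $\det\delta$ is a nonzero element of $\F_q[u]$.

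Let $\Tr$ be the trace from $k$ to $k'$. For $z\in k$,
\[
\Tr\big(t^j\delta(z)\big)=\sum_{m=0}^2\rho^m\Tr\big(\sigma_0^{-m}(t^j)\,v_mz\big)=\Tr\big(f_j(v)z\big).
\]
Put $w_i=\sum_jh_{ij}f_j(v)$. The matrix $(\Tr t^{j+l})_{j,l=0}^2$ has determinant $-27u^2$, and so
\[
\det\big(\Tr(w_it^l)\big)_{i,l=0}^2=-27u^2\det h\,\det\delta.
\]
The left side has absolute value at most $q^3|w_0w_1w_2|$. The right side has absolute value at least $q^6|\det h|$.
\end{proof}

\begin{Remark}
After rescaling the three forms, Proposition \ref{prop:example} gives a family of lattices in $\cB$. It has two diagonal parameters in $k$ and six off-diagonal parameters in $k'$. Its dimension is $2+6/3=4$, which Theorem \ref{thm:main} shows to be the largest possible.
\end{Remark}

\section{On the Existence of Subfield Orbits}

To apply Theorem \ref{thm:formula}, we must know which indices occur. We first construct an orbit for every multiple of $n$, and then prove the converse.

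\begin{Proposition}\label{prop:exist}
Let $n\geq2$, and let $d$ be a positive multiple of $n$. Then $X$ contains a subfield orbit of index $d$.
\end{Proposition}

\begin{proof}
Put $u=t^d$, $F=\F_q(u)$ and $k'=\F_q((1/u))$. Then $[K:F]=[k:k']=d$.

We first find two finite places of $F$ that each have a single place of $K$ above them. One is $u=0$. For the other, write $d=p^ed'$ with $p\nmid d'$. Choose $s$ with $d'\mid q^s-1$, and let $P\in\F_q[u]$ be the minimal polynomial of a generator $c$ of $\F_{q^s}^\times$. The element $c'=c^{1/p^e}$ is also a generator, so $T^{d'}-c'$ is irreducible over $\F_{q^s}$ by \cite[Theorem 3.75]{LN}. Hence $P(t^d)$ is the $p^e$-th power of an irreducible polynomial of degree $sd'$, as required. The local degree at both places is $d$.

By the description of the Brauer group of a global field \cite{Weil}, there is a central division algebra $\fD$ of degree $n$ over $F$ with invariants $1/n$ and $-1/n$ at these two places and $0$ elsewhere. Extension of scalars multiplies each invariant by the local degree. Since $n\mid d$, we may identify $\fD\otimes_FK$ with $M_n(K)$. The algebra $\fD$ is split at infinity, so $\fB\coloneqq\fD\otimes_Fk'\subset M_n(k)$ is isomorphic to $M_n(k')$. By the Skolem--Noether theorem, there is $g\in\GL_n(k)$ with $g\fB g^{-1}=M_n(k')$.

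The ring $\fD\cap M_n(R)$ is an $\F_q[u]$-order in $\fD$. Its elements of reduced norm one form a subgroup $\Lambda$ of $\SL_n(R)$. Since $\fD$ is a division algebra, $\Lambda$ is a cocompact lattice in the norm one group $\fB^1$ of $\fB$; see \cite[Chapter I, \S3.2]{MargulisBook}. Choose a diagonal matrix $\lambda$ with $\det(\lambda g)=1$. Then $L=\lambda\SL_n(k')\lambda^{-1}$ equals $(\lambda g)\fB^1(\lambda g)^{-1}$, and its orbit through $\lambda gR^n$ is compact.
\end{proof}

The converse needs a form of the Borel density theorem. We prove it by a recurrence argument in the manner of Furstenberg \cite{Furstenberg}, which also covers inseparable extensions.

\begin{Lemma}\label{lem:density}
Let $k_0\subset k'$ be infinite closed subfields of $k$, and let $\Lambda$ be a lattice in $\SL_n(k')$. Then $\Lambda$ spans $M_n(k')$ over $k_0$.
\end{Lemma}

\begin{proof}
Let $W$ be the $k_0$-span of $\Lambda$. The map $g\Lambda\mapsto gW$ is well defined and continuous, with values in a Grassmannian of $k_0$-subspaces of $M_n(k')$. Take $y\in k_0$ with $|y|>1$. Put $a=\diag(y^{e_1},\dots,y^{e_n})$, where the integers $e_i$ are distinct and have sum zero.

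Left multiplication by $a$ is diagonalizable over $k_0$, with eigenspaces $E_{ii}M_n(k')$. Its eigenvalues on every exterior power are powers of $y$. So, for any subspace $W'$, the sequence $a^TW'$ converges as $T\to\infty$ to a subspace fixed by $a$. By Poincar\'e recurrence, $gW$ is itself fixed by $a$ for almost every $g$, and by continuity for every $g\in\SL_n(k')$.

Thus $W$ is stable under left multiplication by all the idempotents $g^{-1}E_{ii}g$. For $g=I+zE_{ij}$, with $z\in k'$ and $i\neq j$, this idempotent is $E_{ii}+zE_{ij}$. These matrices generate $M_n(k')$ as a ring. Since $I\in W$, we conclude that $W=M_n(k')$.
\end{proof}

\begin{Proposition}\label{prop:divisible}
If $n$ is prime, the index of every subfield orbit is a multiple of $n$.
\end{Proposition}

\begin{proof}
Let $L=\lambda\SL_n(k')\lambda^{-1}$ have a compact orbit through $gR^n$, and let $d=[k:k']$. Put
\[
\fB\coloneqq g^{-1}\lambda M_n(k')\lambda^{-1}g,\qquad \fB^1\coloneqq g^{-1}Lg,\qquad\Lambda\coloneqq\fB^1\cap\SL_n(R).
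\]
Then $\Lambda$ is a cocompact lattice in $\fB^1$, and in particular it is infinite. By Lemma \ref{lem:density}, it contains a basis $\gamma_1,\dots,\gamma_{n^2}$ of $\fB$ over $k'$. This is also a basis of $M_n(k)$ over $k$, and hence of $M_n(K)$ over $K$.

Let $F\coloneqq K\cap k'$ and $\fD\coloneqq\fB\cap M_n(K)$. Elements of $\fD$ have traces in $F$, and the matrix $(\tr\gamma_i\gamma_j)$ is invertible. Solving for coordinates gives
\begin{equation}\label{eq:form}
\fD=F\gamma_1\oplus\dots\oplus F\gamma_{n^2}.
\end{equation}
So $\fD\otimes_FK=M_n(K)$, and $\fD$ is central simple of degree $n$ over $F$.

Next we show that $[K:F]=d$. An element $\gamma\in\Lambda$ is determined by the traces $\tr(\gamma\gamma_i)$, which lie in $R\cap k'$. Since $\Lambda$ is infinite, $F$ contains a nonconstant polynomial $y$. Let $k_0\subset k'$ be the closure of $F$. By \eqref{eq:form}, the $k_0$-span of $\Lambda$ is $\bigoplus_ik_0\gamma_i$. Lemma \ref{lem:density} then forces $k_0=k'$. Put $F_1=\F_p(y)$ and $k_1=\F_p((1/y))$. The only pole of $y$ in $K$ is at infinity, so $K\otimes_{F_1}k_1=k$. The subfield $F\otimes_{F_1}k_1$ is the closure of $F$, which is $k'$. Comparing degrees gives $[K:F]=[k:k']=d$.

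Suppose that $\fD$ is not a division algebra. Since $n$ is prime, $\fD\cong M_n(F)$. Then $K^n$ has a simple submodule $\fD v$ of dimension $n$ over $F$, and after scaling we may take $v\in R^n$. The nonzero $\fB$-module $\fB v$ has dimension at most $n$ over $k'$, so it is the standard module. The group $\fB^1\cong\SL_n(k')$ is transitive on its nonzero vectors. Hence $Lgv$ accumulates at $0$, which contradicts Mahler's criterion.

Therefore $\fD$ is a division algebra, and $K^n$ is a vector space over it. Counting dimensions over $F$ gives $n^2\mid nd$.
\end{proof}

\begin{Theorem}\label{thm:main}
Let $q$ be any prime power and $n$ an odd prime. The dimensions of the nonempty compact $A$-invariant subsets of $X$ are exactly the numbers
\[
n-1\qquad\text{and}\qquad(n-1)\Big(1+\frac1j\Big),\quad j=1,2,3,\dots
\]
The set of lattices with bounded diagonal orbit satisfies
\[
\dimH\cB=2(n-1),
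\]
and this dimension is attained on a compact invariant subset.
\end{Theorem}

\begin{proof}
By Theorem \ref{thm:formula} and Proposition \ref{prop:divisible}, every nonempty compact invariant set has one of the listed dimensions. The value $(n-1)(1+1/j)$ is attained by $ALx$, where $Lx$ is a subfield orbit of index $nj$; see Propositions \ref{prop:exist} and \ref{prop:orbit}. The value $n-1$ is attained by a compact $A$-orbit. Such an orbit is provided by Dirichlet's unit theorem, applied to an extension of $K$ of degree $n$ in which infinity splits completely.

By \eqref{eq:union}, the set $\cB$ is a countable union of compact invariant sets. Hence $\dimH\cB\leq2(n-1)$, and the case $j=1$ gives equality.
\end{proof}

\begin{Corollary}
Let $n$ be an odd prime. The matrices $g\in\GL_n(k)$ such that
\[
\inf_{v\in R^n\setminus\{0\}}\ \prod_{i=1}^n|(gv)_i|>0
\]
form a set of Hausdorff dimension $2n-1$.
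\end{Corollary}

\begin{proof}
Write $g=\diag(\det g,1,\dots,1)\,g'$ with $g'\in G$. The condition says that $g'R^n\in\cB$. So the set is locally bi-Lipschitz equivalent to the product of a ball of $k$ with a relatively open part of $\cB$. A ball of $k$ has Hausdorff and box dimension $1$, and it therefore adds exactly $1$ to the dimension.
\end{proof}

\section*{Conclusions and Outlook}

For odd prime $n$, the dimension of a compact invariant set is determined by the subfield orbits that it contains, and these orbits come from division algebras. The largest ones correspond to subfields of index $n$. They account for the factor $2$ between our result and its real counterpart.

For composite $n$, Propositions \ref{prop:orbit} and \ref{prop:exist} still give $\dimH\cB\geq2(n-1)$, but we have not proved the matching upper bound. The counting arguments do not use primality. What remains is to estimate the entropy of the additional groups that occur in the classification of \cite{ELM}. Our results also leave Littlewood's conjecture over $\F_q((1/t))$ undecided. The lattices attached to that problem contain vectors on the coordinate axes, so they lie outside $\cB$.

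\end{document}
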